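\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\wh}{\widehat}
\newcommand{\PT}{\mathcal P(\T)}
\newcommand{\Pc}{\mathcal P_c(\T)}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Kaz}{Kaz}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ini}{in}

\title[Large Fourier coefficients on multiplicative semigroups]
{Large Fourier coefficients on multiplicative semigroups: two-sided bounds, Kazhdan sets and rigidity}
\author{Claude}
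\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Badea and Grivaux proved that for every finitely generated multiplicative semigroup $E$ of positive integers, some continuous probability measure on the circle has Fourier coefficients bounded away from $0$ on $E$. We sharpen their lower bound and prove upper bounds. If $E$ contains eight pairwise coprime integers greater than $1$, the coefficients cannot all be close to $1$ in modulus: $E$ is a Kazhdan set and is not a rigidity sequence. This answers in higher rank two questions which remain open for $\{2^k3^{k'}\}$. For the semigroup generated by the first $r$ primes, the best lower bound tends to $0$ as $r$ grows. We also show that the continuous probability measures invariant under seven multiplicatively independent integers form a compact set. The proofs rest on a variant of Roth's method whose bounds are polynomial in the dimension.
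\end{abstract}

\maketitle

\section{Introduction}

We identify the circle $\T$ with $\R/\Z$ and write $\|x\|$ for the distance from $x$ to $\Z$. Let $\PT$ be the set of Borel probability measures on $\T$, and $\Pc$ the subset of continuous (atomless) ones. We put $\wh\mu(n)=\int e^{2i\pi nx}\,d\mu(x)$. If $\tilde\mu$ is the image of $\mu$ under $x\mapsto -x$, then $\mu*\tilde\mu$ has Fourier coefficients $|\wh\mu(n)|^2$, and it is continuous when $\mu$ is. A \emph{semigroup} always means a multiplicative semigroup of positive integers containing $1$. For an infinite semigroup $E$, limits along $E$ are taken as $n\to\infty$, $n\in E$, and we set
\[
\delta(E)=\sup_{\mu\in\Pc}\ \inf_{n\in E}|\wh\mu(n)|.
\]

\subsection*{Lyons' conjecture and its failure}
Furstenberg's conjecture predicts that Lebesgue measure is the only continuous probability measure invariant under a non-lacunary semigroup. Rudolph \cite{Ru} and Johnson \cite{Jo} proved it for ergodic measures of positive entropy. Einsiedler and Fish \cite{EFi} proved it for semigroups of polynomial growth, a class containing no finitely generated semigroup.

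Lyons \cite{Ly} proposed a stronger statement with no invariance in it, according to which $\delta(E)=0$ for every non-lacunary $E$. Badea and Grivaux disproved it. Building on a construction of Fayad and Thouvenot \cite{FT}, they showed that $\delta(E)>0$ for every finitely generated $E$ \cite[Th.~2.1]{BG}. They also showed that $\delta(F)\ge1/2$ for the Furstenberg set $F=\{2^k3^{k'}\,;\,k,k'\ge0\}$ \cite[Th.~2.2]{BG}. See \cite{BG2} for related results on measures invariant under a single integer.

The known estimates in the other direction involve entropy. Burton and Juschenko \cite{BJ} recently proved that for non-lacunary $E$, the number $\inf_{n\in E}|\wh\mu(n)|$ is at most $1$ minus the upper entropy dimension of $\mu$. This says nothing about measures of dimension zero, and so gives no upper bound for $\delta(E)$.

\subsection*{Kazhdan sets and rigidity sequences}
By the spectral theorem (see \cite[Sec.~5]{BG}), the Kazhdan constant of a set $Q\subseteq\Z$ is given by
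\[
\Kaz(Q)^2=2\inf_{\mu}\ \sup_{n\in Q}\bigl(1-\Re\,\wh\mu(n)\bigr),
\]
where $\mu$ ranges over the probability measures with $\mu(\{0\})=0$. Restricting $\mu$ to $\Pc$ gives the modified constant $\widetilde\Kaz(Q)\ge\Kaz(Q)$. The set $Q$ is a \emph{Kazhdan set} if $\Kaz(Q)>0$.

An increasing sequence $(n_k)$ is a \emph{rigidity sequence} if some weakly mixing system is rigid along it. Equivalently, $\wh\mu(n_k)\to1$ for some $\mu\in\Pc$ \cite{BDLR,EG}. Rigidity sequences are never Kazhdan sets \cite{BGM}.

It is asked in \cite[Sec.~6.2]{BG} whether $F$ is a Kazhdan set, and in \cite{BDLR} whether it is a rigidity sequence. The second question is still listed as open in \cite{BJ}. To our knowledge, no finitely generated semigroup was known to be a Kazhdan set, or even to fail to be a rigidity sequence. We settle both questions for semigroups with at least eight pairwise coprime generators. We do not settle them for $F$.

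\section{Main results}

Let $E$ be generated by integers $p_1,\dots,p_r\ge2$, and put
\[
\omega=\max_{w}\ \min_{1\le j\le r}\ \sum_{\ell\mid p_j}w_\ell ,
\]
where $w=(w_\ell)$ ranges over the probability vectors indexed by the primes dividing $p_1\cdots p_r$. We always have $\omega\ge1/r$, with equality exactly when the $p_j$ are pairwise coprime. The generators $6,10,15$, for instance, give $\omega=2/3$. Our first result makes \cite[Th.~2.1]{BG} two-sided.

\begin{theorem}\label{ThA}
Let $E$ and $\omega$ be as above.
\begin{enumerate}
\item[(i)] We have $\delta(E)\ge\omega$. If $\omega<1$, there is a measure $\mu\in\Pc$ with nonnegative Fourier coefficients such that $\wh\mu(n)>\omega$ for every $n\in E$.
\item[(ii)] Suppose that for every prime $\ell$, the semigroup $E$ contains seven multiplicatively independent integers not divisible by $\ell$. Then there is $c>0$ such that
\[
\limsup_{n\in E}\bigl(1-\Re\,\wh\mu(n)\bigr)\ge c\,\bigl(1-\mu(\{0\})\bigr)\quad\text{for every }\mu\in\PT .
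\]
Hence $\delta(E)\le\sqrt{1-c}$, the set $E$ is a Kazhdan set, and its increasing enumeration is not a rigidity sequence.
\end{enumerate}
In particular, if $r\ge8$ and the $p_j$ are pairwise coprime, then
\[
1/r\le\delta(E)<1\qquad\text{and}\qquad 0<\Kaz(E)\le\widetilde\Kaz(E)\le\sqrt{2-2/r}.
\]
\end{theorem}

Part (i) is a short refinement of the construction of \cite{BG}. For $F$ it reaches the value $1/2$ itself, which was left open there. The substance of the theorem is part (ii), which passes to every semigroup containing $E$. Some hypothesis on the primes is needed in (ii), since $\omega=1$ when one prime divides all the generators.

The measures of \cite{BG} have large coefficients because multiplication by a large $n\in E$ sends a proportion about $1/r$ of their mass close to $0$. This proportion has the best possible order.

\begin{theorem}\label{ThB}
There is an absolute constant $C$ with the following property. If $E$ is generated by $r$ distinct primes, there is $\eta>0$ such that
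\[
\frac1r\le\sup_{\mu\in\Pc}\ \liminf_{n\in E}\ \mu\bigl(\{x\,;\,\|nx\|\le\eta\}\bigr)\le\frac Cr .
\]
Moreover, if $E_r$ is generated by the first $r$ primes, then $\delta(E_r)\to0$ as $r\to\infty$.
\end{theorem}

Thus Lyons' conjecture, although false for each $E_r$, holds in the limit. For invariant measures we obtain the following statement, with no entropy assumption.

\begin{theorem}\label{ThC}
Let $q_1,\dots,q_7$ be multiplicatively independent positive integers, and let $\mathcal I$ be the set of $\mu\in\PT$ invariant under the seven maps $x\mapsto q_ix$. For every $\varepsilon>0$ there is $\eta>0$ such that
\[
\mu\bigl(\{x\,;\,0<\|x\|\le\eta\}\bigr)\le\varepsilon\quad\text{for every }\mu\in\mathcal I .
\]
Consequently $\mathcal I\cap\Pc$ is $w^*$-compact, and there is $c>0$ such that $|\wh\mu(n)|\le1-c$ for all $\mu\in\mathcal I\cap\Pc$ and all $n\ne0$.
\end{theorem}

\subsection*{Exceptional scales}
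The upper bounds all come from one Diophantine statement. Fix a nonempty finite set $\mathsf P$ of primes, and put $S=\mathsf P\cup\{\infty\}$ and $\sigma=|S|$. Let $\mathcal U$ be the semigroup generated by $\mathsf P$. With the usual absolute values, $\sum_{v\in S}\log|u|_v=0$ for $u\in\mathcal U$.

A finite family $(u_i)$ in $\mathcal U$ has \emph{width at most $\tau$} if every nonempty set $I$ of indices has a subset of at most $\tau$ elements which contains, for each $v\in S$, an index maximizing $|u_i|_v$ on $I$. Every family has width at most $\sigma$. A pairwise coprime family has width at most $3$, since two indices serve for all the primes. For integers $\tau\ge1$ and $K\ge2$, put
\[
n_\tau(K)=\lfloor3\tau KH_{3K}\rfloor+1,\qquad\text{where }H_k=1+\tfrac12+\dots+\tfrac1k,\quad H_0=0 .
\]

\begin{definition}
Fix $\mathsf P$ and $\tau$. Let $j\ge0$ be an integer, $s=2^j$ and $n=n_\tau(K)$. We call $j$ \emph{$K$-exceptional} if there are $x\in\R$, a family $u_1,\dots,u_n\in\mathcal U$ of width at most $\tau$, and \emph{pairwise distinct} rationals $\gamma_1,\dots,\gamma_n$ such that, for all $i$,
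\[
u_i\le e^{Ks},\qquad u_i\gamma_i\in\Z,\qquad u_i|x-\gamma_i|\le e^{-s}.
\]
\end{definition}

\begin{theorem}\label{ThD}
For every $K\ge2$, the number of $K$-exceptional integers is at most $CK^5(\log K)^2$, where $C$ depends only on $\sigma$ and $\tau$.
\end{theorem}

This belongs to the circle of ideas of the Subspace Theorem, whose use for simultaneous congruences between powers goes back to \cite{BCZ}. What matters for us is that the bound is polynomial in $K$. The interval theorem of Evertse and Ferretti \cite[Th.~1.2]{EF} contains a factor $2^{2n}$, which would make the series in Section \ref{Sec4} diverge in every rank.

As in Schmidt's work \cite{Sc}, we combine successive minima with Roth's lemma. The auxiliary polynomial is built from a law of large numbers, following Faltings and W\"ustholz \cite{FW} and \cite{EF}. The difference is that we take no exterior powers. We keep the whole flag of successive minima, and degenerate it until it depends on a single rational number of large height.

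\subsection*{Organization of the paper}
Theorem \ref{ThD} is proved in Section \ref{Sec3}. In Section \ref{Sec4} we deduce that an orbit of a semigroup of rank seven spends little time near $0$, unless it comes extremely close to $0$. Section \ref{Sec5} contains the proofs of Theorems \ref{ThA}, \ref{ThB} and \ref{ThC}, and two questions.

\section{Proof of Theorem \ref{ThD}}\label{Sec3}

For a reduced fraction, put $\hgt(a/b)=\log\max(|a|,|b|)$. For a polynomial $G$, let $|G|_1$ be the sum of the absolute values of its coefficients. Besides Minkowski's second theorem and Siegel's lemma, we use Evertse's form of Roth's lemma (\cite[Th.~3]{Ev}; see also \cite[Lemma~A.7]{BE}).

\begin{theorem}[\cite{Ev}]\label{Roth}
Let $m\ge2$ and $0<\Theta\le1$, and let $d_1,\dots,d_m$ be positive integers with $d_h/d_{h+1}\ge2m^2/\Theta$ for $h<m$. Let $G\in\Z[X_1,\dots,X_m]$ be nonzero, of degree at most $d_h$ in $X_h$. Let $\beta_1,\dots,\beta_m\in\Q$ satisfy
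\[
d_h\hgt(\beta_h)>(3m^2/\Theta)^m\,(d_1+\dots+d_m+\log|G|_1)\quad\text{for all }h.
\]
Then $\partial_1^{t_1}\cdots\partial_m^{t_m}G(\beta_1,\dots,\beta_m)\ne0$ for some $(t_h)$ with $\sum_ht_h/d_h<m\Theta$.
\end{theorem}

We also need a combinatorial lemma. Its proof uses the greedy algorithm for matroids \cite{Ed}.

\begin{lemma}\label{Comb}
Let $u_1,\dots,u_n\in\mathcal U$ have width at most $\tau$, and let $P_1,\dots,P_n$ be distinct points of $\Q^k$, where $k\ge1$ and $n>\tau kH_k$. There is a set $I$ of indices, whose points span an affine space of some dimension $d\ge1$, with the following property. For each $v\in S$ there are an index $i_v$ maximizing $|u_i|_v$ on $I$ and a set $B_v\subseteq I$ such that $(P_i-P_{i_v})_{i\in B_v}$ is a basis of the direction of that affine space, and
\[
\sum_{v\in S}\sum_{i\in B_v}\log|u_i|_v\ge0 .
\]
\end{lemma}

\begin{proof}
Among the sets $I$ of affine dimension $d\ge1$ with $|I|>\tau dH_d$, choose one with $d$ minimal. The set of all indices shows that such sets exist. Choose the $i_v$ so that they take at most $\tau$ values, and let $I'$ be $I$ with these values removed. Then $T:=|I'|>\tau dH_{d-1}$.

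Fix $v$. Let $A\subseteq I'$ be nonempty, and let $\rho\ge1$ be the rank of $(P_i-P_{i_v})_{i\in A}$. If $\rho<d$, the minimality of $d$, applied to $A\cup\{i_v\}$, gives $|A|\le\tau\rho H_{d-1}<\rho T/d$. So $\rho\ge d|A|/T$ in all cases.

Order $I'$ so that the numbers $\log|u_i|_v$ form a nonincreasing sequence $l_1,\dots,l_T$. Let $\rho_t$ be the rank of the first $t$ vectors $P_i-P_{i_v}$, and let $B_v$ consist of the indices at which this rank increases. We have $\rho_t\ge dt/T$ and $\rho_T=d$, so
\[
\sum_{i\in B_v}\log|u_i|_v=\sum_{t<T}\rho_t(l_t-l_{t+1})+d\,l_T\ge\frac dT\sum_{i\in I'}\log|u_i|_v .
\]
The right-hand sides add up to $0$ as $v$ runs over $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThD}]
Constants denoted by $C$ depend only on $\sigma$ and $\tau$. Put $n=n_\tau(K)$ and $N=n-1$, so that $3K<N\le CK\log K$.

\medskip
\noindent\emph{The lattice attached to one scale.}
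Let $j\ge C\log K$ be $K$-exceptional, with data $x,u_i,\gamma_i$, and put $s=2^j$ and $D=Ks$. For $C$ large we have $s\ge4(\sigma+2)\log(6K)$ and $\log N!\le D/2$.

Identify $\Q^N$ with $\{z\in\Q^n\,;\,z_n=0\}$, and write $\one_1,\dots,\one_N$ for its standard basis. For $v\in S$, fix an index $i(v)$ maximizing $|u_i|_v$, and put
\[
L_{v,i}(z)=z_i-z_{i(v)},\qquad |z|_v^*=\max_{i}|u_i|_v\,|L_{v,i}(z)|_v .
\]
Since $z_i=L_{v,i}-L_{v,n}$, the forms $L_{v,i}$ with $i\ne i(v)$ are a basis of the integral linear forms on $\Q^N$. Let $\Lambda$ be the lattice of those $z\in\Q^N$ whose denominators lie in $\mathcal U$ and which satisfy $|z|_p^*\le1$ for all $p\in\mathsf P$. Let $\lambda_1\le\dots\le\lambda_N$ be the \emph{logarithms} of its successive minima for the norm $|\cdot|_\infty^*$, attained at independent vectors $w_1,\dots,w_N\in\Lambda$.

The covolume of $\Lambda$ is $\prod_{p\in\mathsf P}\prod_{i\ne i(p)}|u_i|_p$, and the unit ball has volume $2^N\prod_{i\ne i(\infty)}u_i^{-1}$. Minkowski's second theorem therefore gives
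\begin{equation}\label{Mink}
\Xi-\log N!\le\sum_l\lambda_l\le\Xi,\qquad\text{where }\ \Xi=\sum_{v\in S}\sum_{i\ne i(v)}\log|u_i|_v .
\end{equation}
Here $\Xi=-\sum_v\log|u_{i(v)}|_v\ge-D$. The vectors $\one_i/u_i$ satisfy $|\one_i/u_i|^*_v\le1$ for all $v\in S$, so $\lambda_N\le0$. Hence $\sum_l|\lambda_l|\le3D/2$.

\begin{claim}\label{Gap}
There is $k$ with $1\le k\le3K$ such that $\lambda_k\le-s/2$ and $\lambda_{k+1}-\lambda_k\ge D/(9K^2)$, and such that $W=\operatorname{span}(w_1,\dots,w_k)$ contains the vector $z^0=(\gamma_i-\gamma_n)_i$.
\end{claim}

\begin{proof}
Since $u_i\gamma_i\in\Z$ and $|u_i|_p\le|u_{i(p)}|_p$, we have $z^0\in\Lambda$. Since $u_i\le u_{i(\infty)}$, we have $|z^0|^*_\infty\le2e^{-s}$. Thus $\lambda_1\le-s+\log2$. At most $3K$ of the $\lambda_l$ are $\le-s/2$. They cut the interval $[-s+\log2,-s/2]$, whose length is at least $s/3$, into at most $3K$ pieces. One piece has length at least $s/(9K)$, and we take for $k$ the number of $\lambda_l$ not exceeding its left endpoint. Then $\log|z^0|^*_\infty<\lambda_{k+1}$, so $z^0\in W$.
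\end{proof}

Choose a set $J$ of $k$ coordinates and a basis $(r^a)_{a\in J}$ of $W$ such that $r^a_a=1$ and $r^a_{a'}=0$ for $a'\in J\setminus\{a\}$.

\begin{claim}\label{Height}
There are $a\in J$ and $b\notin J$, $b\le N$, such that $\beta=r^a_b$ satisfies
\[
\hgt(\beta)\ge\frac{D}{16(\sigma+1)K^2}.
\]
\end{claim}

\begin{proof}
Let $h_0$ be the largest height of a coordinate of the $r^a$. For $1\le i\le n$, consider the points $P_i=(r^a_i)_{a\in J}$ and $P_i'=((w_l)_i)_{l\le k}$ of $\Q^k$. The two families differ by a linear automorphism. The $P_i$ are distinct, because $z^0\in W$ has distinct coordinates. Apply Lemma \ref{Comb} to them.

Choose $d$ coordinates that are injective on the direction of the affine span of $(P_i)_{i\in I}$, and let $A_v\neq0$ be the determinant of $(P_i-P_{i_v})_{i\in B_v}$ in these coordinates. Define $A_v'$ in the same way from the $P'_i$. The ratio $\xi=A'_v/A_v\in\Q^*$ does not depend on $v$.

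Up to sign, $A_v$ is a determinant of order $d+1$ with one row of ones and $d(d+1)$ entries of height at most $h_0$. So $\hgt(A_v)\le d(d+1)h_0+d\log(d+1)$.

For $i\in I$ we have $|u_i|_v\le|u_{i_v}|_v$. Hence $|u_i|_v|z_i-z_{i_v}|_v$ is at most $|z|_v^*$ when $v$ is a prime, and at most $2|z|_v^*$ when $v=\infty$. It follows that
\[
|A'_p|_p\le\prod_{i\in B_p}|u_i|_p^{-1}\quad(p\in\mathsf P),\qquad
|A'_\infty|\le(2d)^de^{-ds/2}\prod_{i\in B_\infty}u_i^{-1}.
\]
Moreover $|A'_\infty|_p\le1$ for $p\notin\mathsf P$. Apply the product formula to $\xi$, writing $\xi=A'_v/A_v$ at $v\in S$ and $\xi=A'_\infty/A_\infty$ at the other places. With the inequality of Lemma \ref{Comb}, this gives
\[
0\le d\log(2d)-ds/2+(\sigma+1)\bigl(d(d+1)h_0+d\log(d+1)\bigr).
\]
Since $d\le3K$, we get $s/2\le(\sigma+2)\log(6K)+4(\sigma+1)Kh_0$. Thus $h_0\ge s/(16(\sigma+1)K)$. A coordinate of positive height is neither $0$ nor $1$, so it has the stated form.
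\end{proof}

Give the coordinates integer weights $\alpha_1,\dots,\alpha_N$ as follows. The smallest weights go to $J\setminus\{a\}$, then comes a common weight $\alpha_a=\alpha_b$, and then the weights of the remaining coordinates. Apart from $\alpha_a=\alpha_b$, the weights are distinct. For $z\ne0$, let $\alpha(z)$ be the least weight of a nonzero coordinate of $z$, and let $\ini(z)$ be the component of $z$ of that weight. A \emph{triangular change} replaces each $w_l$ by a nonzero rational multiple of itself plus a rational combination of $w_1,\dots,w_{l-1}$.

\begin{claim}\label{Flag}
There are a triangular change $(\tilde w_l)$ of $(w_l)$ and a permutation $\pi$ of $\{1,\dots,N\}$ with $\pi(a)\le k<\pi(b)$, such that
\[
\ini(\tilde w_{\pi(a)})=\one_a+\beta\one_b,\qquad\ini(\tilde w_{\pi(i)})=\one_i\quad(i\ne a).
\]
\end{claim}

\begin{proof}
Treat the $w_l$ in order. If $\ini(w_l)$ is a combination of the earlier initial vectors, subtract from $w_l$ the corresponding combination of earlier vectors. This increases $\alpha(w_l)$, so the process stops. The initial vectors then form a basis. For each $i\ne a,b$, one of them is a multiple of $\one_i$, and the remaining two lie in the plane spanned by $\one_a$ and $\one_b$.

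The span of the first $k$ initial vectors contains $\ini(z)$ for every nonzero $z\in W$. It is therefore spanned by the vectors $\ini(r^i)=\one_i$ for $i\in J\setminus\{a\}$, together with $\ini(r^a)=\one_a+\beta\one_b$. So exactly one of the two initial vectors in the plane has index at most $k$, and it is a multiple of $\one_a+\beta\one_b$. One more subtraction turns the other into a multiple of $\one_b$. It remains to rescale.
\end{proof}

Put $\lambda'_i=\lambda_{\pi(i)}$ for $i\ne b$, and $\lambda'_b=\lambda_{\pi(a)}$. By \eqref{Mink} and Claim \ref{Gap},
\begin{equation}\label{Deficit}
\sum_i\lambda'_i\le\Xi-\frac D{9K^2}.
\end{equation}

\medskip
\noindent\emph{The auxiliary polynomial.}
Set
\[
m=72^2(\sigma+1)^3K^4N,\qquad\Theta=\frac1{72K^2N}.
\]
We shall show that, for $C$ large enough, there are no $K$-exceptional integers $j_1<\dots<j_m$ with
\begin{equation}\label{Sep}
j_1\ge Cm\log K\qquad\text{and}\qquad j_{h+1}-j_h\ge C\log K\quad(h<m).
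\end{equation}
This bounds the number of $K$-exceptional integers by a constant times $m\log K$, which is the theorem.

Suppose that such integers exist, and mark the objects attached to $j_h$ with an index $h$. Put $\Delta=ND_m$, $d_h=\Delta/D_h$ and $\bar d=\sum_hd_h$. The $d_h$ are integers with $d_h\ge N$, and $\bar d\le2\Delta/D_1$. We work with polynomials in $m$ blocks of $N$ variables which are homogeneous of degree $d_h$ in block $h$. Let $\mathcal M$ be the set of their exponents $\ee=(e_{h,i})$. Then $|\mathcal M|\le N^{\bar d}$.

For a real array $c=(c_{h,i})$, write $\langle\ee,c\rangle=\sum e_{h,i}c_{h,i}$. When $\ee$ is uniformly distributed on $\mathcal M$, this variable has mean $M(c)=\sum_h(d_h/N)\sum_ic_{h,i}$. Its variance is
\[
\sum_h\frac{d_h(d_h+N)}{N+1}\,V_h,
\]
where $V_h$ is the variance of $c_{h,i}$ for $i$ uniform. This is the usual formula for uniformly distributed compositions of $d_h$ into $N$ parts. If, for each $h$, the $c_{h,i}$ lie in an interval of length $2D_h$, the variance is thus at most $2m\Delta^2/N$. By Chebyshev's inequality, the proportion of $\ee\in\mathcal M$ with
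\[
|\langle\ee,c\rangle-M(c)|\ge R:=2\Delta\sqrt{(\sigma+1)m/N}
\]
is then at most $1/(2(\sigma+1))$. This applies to the array $\lambda'=(\lambda'_{h,i})$, and to the $\sigma$ arrays $c^v=(\log|u_{h,i}|_v)$, where $i\ne i_h(v)$ in block $h$.

We look for a polynomial $f$ with integer coefficients such that:
\begin{enumerate}
\item[(a)] for each $v\in S$, when $f$ is written in the variables $L_{h,v,i}$, all its monomials satisfy $\langle\ee,c^v\rangle>M(c^v)-R$;
\item[(b)] in the variables $z_{h,i}$, all its monomials satisfy $\langle\ee,\lambda'\rangle<M(\lambda')+R$.
\end{enumerate}
These conditions amount to at most $|\mathcal M|/2$ linear equations in $|\mathcal M|$ unknowns, with integer coefficients bounded by $2^{\bar d}$. Siegel's lemma gives a solution $f\ne0$ with coefficients bounded by $2^{\bar d}|\mathcal M|$. Thus $|f|_1\le(2N^2)^{\bar d}$. In the variables $L_{h,v,i}$, the corresponding bound is $(4N^2)^{\bar d}$.

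Put $g=m\Delta/(9K^2N)$ and
\[
T=M(\lambda')+g-\sigma R-\bar d\log(4N^3).
\]

\begin{claim}\label{Support}
Substitute $z_h=\sum_ly_{h,l}w_{h,l}$ in $f$. Every monomial $y^{\ee}$ of the resulting polynomial satisfies $\langle\ee,\lambda\rangle\ge T$, where $\lambda=(\lambda_{h,l})$.
\end{claim}

\begin{proof}
Let $\xi\ne0$ be the coefficient of $y^\ee$. We have $|L_{h,v,i}(w_{h,l})|_v\le|w_{h,l}|_v^*/|u_{h,i}|_v$. Expanding $f$ in the variables $L_{h,v,i}$ and using (a), we obtain
\begin{align*}
\log|\xi|_p&\le-M(c^p)+R\qquad(p\in\mathsf P),\\
\log|\xi|_\infty&\le-M(c^\infty)+R+\langle\ee,\lambda\rangle+\bar d\log(4N^3).
\end{align*}
Also $|\xi|_p\le1$ for $p\notin\mathsf P$. By \eqref{Deficit},
\[
\sum_{v\in S}M(c^v)=\sum_hd_h\Xi_h/N\ge M(\lambda')+g .
\]
The claim now follows from the product formula.
\end{proof}

\medskip
\noindent\emph{Degeneration and conclusion.}
The conclusion of Claim \ref{Support} is preserved by triangular changes. Indeed, such a change replaces $y_{h,l}$ by a combination of the $y_{h,l'}$ with $l'\ge l$, and $\lambda_{h,l'}\ge\lambda_{h,l}$. So it holds for the bases $(\tilde w_{h,l})$.

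Let $\Omega$ be the largest value of $\langle\ee,\alpha\rangle$ on the monomials of $f$, and let $f_0\ne0$ be the sum of the terms of $f$ that attain it. For $\zeta>0$, let $\phi_\zeta$ multiply each coordinate $z_{h,i}$ by $\zeta^{\alpha_{h,i}}$. The conclusion of the claim also holds for the polynomial $\zeta^\Omega f\circ\phi_\zeta^{-1}$ and the vectors $\zeta^{-\alpha(\tilde w_{h,l})}\phi_\zeta\tilde w_{h,l}$. Letting $\zeta\to0$, we find that it holds for $f_0$ and the vectors $\ini(\tilde w_{h,l})$. By Claim \ref{Flag}, the substitution in block $h$ is now
\begin{equation}\label{Subst}
z_i=y_{\pi(i)}\quad(i\ne b),\qquad z_b=\beta y_{\pi(a)}+y_{\pi(b)},
\end{equation}
where we omit the index $h$.

Fix a monomial $z^{\ee}$ of $f_0$. Collect the terms of $f_0$ that have the same exponents as $z^\ee$ in all variables other than the $z_{h,a_h}$ and $z_{h,b_h}$. In their sum, put $z_{h,b_h}=X_h$ and set every other variable equal to $1$. By homogeneity no two terms merge. We obtain a nonzero $G\in\Z[X_1,\dots,X_m]$, of degree at most $d_h$ in $X_h$, with $|G|_1\le(2N^2)^{\bar d}$.

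By Claim \ref{Height}, $d_h\hgt(\beta_h)\ge\Delta/(16(\sigma+1)K^2)$. The hypotheses of Theorem \ref{Roth} therefore hold as soon as
\[
2^{j_{h+1}-j_h}\ge2m^2/\Theta,\qquad D_1>32(\sigma+1)K^2\bigl(1+\log(2N^2)\bigr)(3m^2/\Theta)^m .
\]
Both inequalities follow from \eqref{Sep} when $C$ is large. Let $(t_h)$ be given by Theorem \ref{Roth}. After the substitution \eqref{Subst}, the polynomial $f_0$ contains the monomial whose factor in block $h$ is
\[
y_{\pi(a)}^{\,e_a+e_b-t_h}\;y_{\pi(b)}^{\,t_h}\prod_{i\ne a,b}y_{\pi(i)}^{\,e_i},
\]
because its coefficient is $\partial_1^{t_1}\cdots\partial_m^{t_m}G(\beta_1,\dots,\beta_m)/(t_1!\cdots t_m!)$. The weight of this monomial is at least $T$. Using (b), we get
\[
T\le\langle\ee,\lambda'\rangle+\sum_ht_h\bigl(\lambda_{h,\pi_h(b_h)}-\lambda_{h,\pi_h(a_h)}\bigr)<M(\lambda')+R+2m\Theta\Delta .
\]
In other words,
\[
g<(\sigma+1)R+2m\Theta\Delta+\bar d\log(4N^3).
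\]
The first two terms on the right equal $g/4$, by the choice of $m$ and $\Theta$. The third is at most $2\Delta\log(4N^3)/D_1$, which is at most $g/4$ by \eqref{Sep}. This contradiction proves Theorem \ref{ThD}.
\end{proof}

\section{From exceptional scales to the density of small values}\label{Sec4}

Let $G$ be generated by multiplicatively independent positive integers $q_1,\dots,q_7$, and put $Q=\log(q_1\cdots q_7)$. For $u=q^a=q_1^{a_1}\cdots q_7^{a_7}$, write $y(u)=(a_i\log q_i)_i\in\R^7$. For $N>0$, let
\[
G_N=\{u\in G\,;\,y(u)\in[0,N)^7\}.
\]
The elements of $G_N$ are less than $e^{7N}$. A cube of side $t\ge Q$ contains $y(u)$ for at most $(2t/N)^7|G_N|$ elements $u$ of $G$.

We shall group the $u$ for which $\|ux\|$ is small according to the fraction approximating $x$. In rank two, these groups are the triangles observed in \cite{DH}. The next lemma, a form of Hoffman's bound \cite{Ho}, controls their shape.

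\begin{lemma}\label{Shape}
There is $C_1\ge1$, equal to $1$ if the $q_i$ are pairwise coprime, with the following property. Let $\gamma\in\Q$ and $u\in G$ satisfy $u\gamma\in\Z$, and let $u_\gamma$ be the smallest element of $G$ with $u_\gamma\gamma\in\Z$. Then
\[
\max_i|y_i(u)-y_i(u_\gamma)|\le C_1\bigl(\log(u/u_\gamma)+Q\bigr).
\]
\end{lemma}

\begin{proof}
In the coprime case $u/u_\gamma\in G$, and the bound is clear. In general, the exponents $a$ with $q^a\gamma\in\Z$ are the integer points of the polyhedron $\Pi$ defined by
\[
a_i\ge0\quad(1\le i\le7),\qquad\sum_ia_i\operatorname{ord}_p(q_i)\ge-\operatorname{ord}_p(\gamma)\quad(p\mid q_1\cdots q_7).
\]
The form $\varphi(a)=\sum a_i\log q_i$ attains its minimum on $\Pi$ at a vertex $a^*$. The tangent cone of $\Pi$ at $a^*$ belongs to a finite family of pointed rational cones, independent of $\gamma$. The form $\varphi$ is nonnegative on this cone and vanishes at no nonzero rational vector, so it is positive on the extreme rays. Hence $|a-a^*|\le C\varphi(a-a^*)$ on $\Pi$, with $C$ independent of $\gamma$.

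Rounding the coordinates of $a^*$ upwards gives an integer point of $\Pi$, so $\log u_\gamma\le\varphi(a^*)+Q$. It remains to apply the previous inequality to the exponents of $u$ and of $u_\gamma$.
\end{proof}

\begin{proposition}\label{Density}
There is a constant $C_2$, which is absolute if the $q_i$ are primes, such that for every $\varepsilon>0$ there is $\eta\in(0,1/2)$ with the following property. Let $x\in\R$, $N>0$ and $0<\theta\le1/2$, and suppose that
\begin{equation}\label{NoDeep}
\|ux\|>e^{-\theta N}\quad\text{for every }u\in G\text{ with }u<e^{7N}.
\end{equation}
Then $\ \#\{u\in G_N\,;\,\|ux\|\le\eta\}\le(\varepsilon+C_2\theta^5)\,|G_N|$.
\end{proposition}

\begin{proof}
Let $\mathsf P$ be the set of primes dividing $q_1\cdots q_7$, and take $\tau=\sigma$. By Theorem \ref{ThD}, a large enough $j$ is not $2$-exceptional. For such $j$, let $K_j\in[2,\infty]$ be the supremum of the powers $K$ of two such that $j$ is not $K'$-exceptional for any of $K'=2,4,\dots,K$. If $K_j=K<\infty$, then $j$ is $2K$-exceptional. So Theorem \ref{ThD} gives
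\begin{equation}\label{Series}
\sum_jK_j^{-11/2}\le C\sum_{K=2,4,8,\dots}K^5(\log K)^2K^{-11/2}<\infty .
\end{equation}
We take $\eta=\exp(-2^{j_0})$, where $j_0$ is large and in particular $2^{j_0}\ge Q$.

To each $u\in G_N$ with $\|ux\|\le\eta$ attach the fraction $\gamma$ such that $u\gamma$ is the integer nearest to $ux$. Write $u_\gamma|x-\gamma|=e^{-L_\gamma}$. Since $u_\gamma\le u<e^{7N}$, condition \eqref{NoDeep} gives $2^{j_0}\le L_\gamma<\theta N$. We also have $\log(u/u_\gamma)\le L_\gamma$.

Say that $\gamma$ has \emph{scale} $j$ if $2^j\le L_\gamma<2^{j+1}$. By Lemma \ref{Shape}, the points $y(u)$ for the $u$ attached to such a $\gamma$ lie in a cube of side $6C_12^j$. These $u$ therefore make up a proportion at most $(12C_12^j/N)^7$ of $G_N$.

Fix a scale $j$ that occurs. Let $K$ be the largest power of two not exceeding $\min(K_j,N/2^j)$. Then $K\ge2$, and $j$ is not $K$-exceptional. We claim that a cube of side $K2^j/7$ contains $y(u_\gamma)$ for fewer than $n_\sigma(K)$ fractions $\gamma$ of scale $j$. Otherwise, take $n_\sigma(K)$ such fractions, and let $u_0\in G$ have as exponents the coordinatewise minimum of the exponents of their $u_\gamma$. The real number $u_0x$, the integers $u_\gamma/u_0\le e^{K2^j}$ and the distinct rationals $u_0\gamma$ would show that $j$ is $K$-exceptional.

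All the points $y(u_\gamma)$ lie in $[0,7N)^7$, which is covered by at most $(50N/(K2^j))^7$ such cubes. So the fractions of scale $j$ account for a proportion of $G_N$ at most
\[
(600C_1)^7n_\sigma(K)K^{-7}\le C'\bigl(K_j^{-11/2}+(2^j/N)^{11/2}\bigr),
\]
where $C'$ depends only on $C_1$ and $\sigma$. Sum over the $j$ with $2^{j_0}\le2^j<\theta N$. By \eqref{Series}, the first terms contribute at most $\varepsilon$ if $j_0$ is large. The second terms contribute at most $C_2\theta^5$, with $C_2$ depending only on $C'$. For prime generators, $C_1=1$ and $\sigma=8$.
\end{proof}

\section{Applications}\label{Sec5}

\subsection{Proof of Theorem \ref{ThA}}
For the lower bound we use the following result \cite[Th.~2.3]{BG}. Let $(n_k)$ be a strictly increasing sequence of integers such that $\{x\in\T\,;\,\|n_kx\|\to0\}$ is dense. Then for every $\varepsilon>0$ there is $\mu\in\Pc$ with $\wh\mu(n_k)\to1$ and $\sup_k|\wh\mu(n_k)-1|<\varepsilon$.

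\begin{proof}[Proof of part \textup{(i)}]
Let $w$ attain the maximum defining $\omega$. For each $n\in E$, fix a factorization $n=\prod p_j^{k_j}$ and an index $j(n)$ with $k_{j(n)}$ maximal. For a prime $\ell$, let $E(\ell)=\{n\in E\,;\,\ell\mid p_{j(n)}\}$. On this set, $\operatorname{ord}_\ell(n)\ge\log n/\log(p_1\cdots p_r)$.

Fix $\varepsilon\in(0,1)$ and $N\ge1$. The quoted result applies to the union of $E(\ell)$, $\{1,\dots,N\}$ and the powers of $\ell$, since the fractions with denominator a power of $\ell$ are dense. Convolving the resulting measure with its reflection, we obtain $\rho^{(\ell)}\in\Pc$ with nonnegative coefficients, which are at least $1-\varepsilon$ on this union and tend to $1$ along it. The measure $\rho=\sum_\ell w_\ell\rho^{(\ell)}$ then satisfies
\begin{equation}\label{Rho}
\wh\rho\ge\omega-\varepsilon\ \text{ on }E,\qquad\wh\rho\ge1-\varepsilon\ \text{ on }\{1,\dots,N\},\qquad\liminf_{n\in E}\wh\rho(n)\ge\omega .
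\end{equation}
In particular $\delta(E)\ge\omega$.

Suppose now that $\omega<1$, and take $\varepsilon=(1-\omega)/7$ and $N_0=0$. Given $\rho_1,\dots,\rho_{k-1}$, choose $N_k>N_{k-1}$ such that $\wh\rho_i(n)\ge\omega-2^{-k}\varepsilon$ for all $i<k$ and all $n\in E$ with $n>N_k$. Then choose $\rho_k$ satisfying \eqref{Rho} with $N=N_k$. Put $\mu=\sum_{k\ge1}2^{-k}\rho_k$.

Let $n\in E$, with $N_{k-1}<n\le N_k$. Consider the sum $\wh\mu(n)-\omega=\sum_i2^{-i}(\wh\rho_i(n)-\omega)$. The terms with $i\le k-2$ contribute at least $-2\cdot2^{-k}\varepsilon$. Those with $i=k-1$ or $i>k$ contribute at least $-3\cdot2^{-k}\varepsilon$. The term $i=k$ is at least $2^{-k}(1-\omega-\varepsilon)$. Hence $\wh\mu(n)-\omega\ge2^{-k}\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of part \textup{(ii)}]
Fix multiplicatively independent $q_1,\dots,q_7\in E$, and define $G$ and $Q$ as in Section \ref{Sec4}. For each prime $\ell$ dividing $q_1\cdots q_7$, fix a semigroup $G^\ell\subseteq E$ generated by seven independent integers prime to $\ell$.

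Say that a finite set $A$ of integers \emph{detects} $x$ if $\|ux\|>\eta$ for at least half of the $u\in A$. By Proposition \ref{Density}, we can fix $\theta$ and $\eta$ so that \eqref{NoDeep} implies that $G_N$ detects $x$, and so that the same holds for each $G^\ell$.

For an integer $M\ge1$, put
\[
N'=2QM/\theta,\qquad N=(7N'+3QM)/\theta .
\]
The ratio $N/M$ is constant, so we can fix an integer $B\ge1+7N/(M\log2)$ independent of $M$. Let $\mathcal F_M$ be the family consisting of $G_N$ and of the sets $q^{Mb}G^\ell_{N'}$, for $b\in\{0,\dots,B\}^7$ and $\ell\mid q_1\cdots q_7$. It is indexed by a finite set whose cardinality $Z$ does not depend on $M$.

\begin{claim}\label{Detect}
If $x\notin\Z$ and $M$ is large enough, some member of $\mathcal F_M$ detects $x$.
\end{claim}

\begin{proof}
Suppose that $G_N$ does not detect $x$. Then there are $u=q^a<e^{7N}$ and $\gamma\in u^{-1}\Z$ with $u|x-\gamma|\le e^{-\theta N}$. If $M$ is so large that $e^{-\theta N}<\|x\|$, then $\gamma\notin\Z$.

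Put $b^*_i=\lceil a_i/M\rceil\le B$. Then $q^{Mb^*}\gamma\in\Z$ and $q^{Mb^*}\le ue^{QM}$. Going from $0$ to $b^*$ by unit steps, we find $b\le b^*$ and an index $i$ such that $\gamma'=q^{Mb}\gamma$ is not an integer but $q_i^M\gamma'$ is. The denominator of $\gamma'$ is thus at most $e^{QM}$, and it has a prime factor $\ell$ dividing $q_i$. The point $x'=q^{Mb}x$ satisfies $|x'-\gamma'|\le e^{QM-\theta N}$.

Let $u'\in G^\ell$ with $u'<e^{7N'}$. Since $\ell\nmid u'$, the number $u'\gamma'$ is not an integer. Therefore
\[
\|u'x'\|\ge e^{-QM}-e^{7N'+QM-\theta N}=e^{-QM}-e^{-2QM}>e^{-2QM}=e^{-\theta N'}.
\]
This is \eqref{NoDeep} for $G^\ell$, $x'$ and $N'$. So $G^\ell_{N'}$ detects $x'$, which means that $q^{Mb}G^\ell_{N'}$ detects $x$.
\end{proof}

Let $\mu\in\PT$. By Claim \ref{Detect} and Fatou's lemma,
\[
\liminf_{M\to\infty}\sum_{A\in\mathcal F_M}\frac1{|A|}\sum_{n\in A}\bigl(1-\Re\,\wh\mu(n)\bigr)\ge\frac{1-\cos2\pi\eta}2\,\bigl(1-\mu(\{0\})\bigr).
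\]
The sets $A$ are contained in $E$, and their cardinalities tend to infinity. The inequality in (ii) follows, with $c=(1-\cos2\pi\eta)/(2Z)$. It gives $\Kaz(E)\ge\sqrt{2c}$ and rules out rigidity. Applied to $\mu*\tilde\mu$ with $\mu\in\Pc$, it gives $\delta(E)^2\le1-c$.

Finally, a prime divides at most one of eight pairwise coprime integers greater than $1$, and the other seven are multiplicatively independent. Together with (i), this proves the last assertion of the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{ThB}}
For the lower bound, take the measure $\rho=\sum_\ell\rho^{(\ell)}/r$ constructed above. For every $\eta>0$, the $\rho^{(\ell)}$-measure of $\{x\,;\,\|nx\|\le\eta\}$ tends to $1$ along $E(\ell)$, and the sets $E(\ell)$ cover $E$.

For the upper bound we may assume $r\ge7$. Form $M=\lfloor r/7\rfloor$ disjoint groups of seven primes, generating semigroups $G^1,\dots,G^M$. Choose $\eta$ so that Proposition \ref{Density} holds for all of them with $\varepsilon=1/M$. Fix a power of two $T_0\ge2$ with $T_0^5\ge M$. Let $x\notin\Z$, and let $N$ be a power of two which is large in terms of $x$ and $E$.

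For $T\in\{2,4,\dots,T_0\}$, let $Y_T$ be the set of indices $g$ for which some $u\in G^g$ satisfies $u<e^{7N}$ and $\|ux\|\le e^{-N/T}$. These sets increase with $T$. Choose one such $u$ for each $g\in Y_T$. The chosen integers are pairwise coprime. The corresponding fractions are distinct, since a common value would be an integer within $e^{-N/T}$ of $x$. Apply Theorem \ref{ThD} with $\mathsf P$ the set of all $r$ primes, $\tau=3$ and $K=7T$. For $N$ large, the integer $\log_2(N/T)$ is not $K$-exceptional, so $|Y_T|<n_3(7T)$.

Let $\pi_g$ be the proportion of $u\in G^g_N$ with $\|ux\|\le\eta$. If $g\notin Y_T$, Proposition \ref{Density} gives $\pi_g\le1/M+C_2T^{-5}$. Treating separately the indices in $Y_2$, those in the sets $Y_{2T}\setminus Y_T$ and those outside $Y_{T_0}$, we obtain
\[
\sum_{g=1}^M\pi_g\le n_3(14)+1+C_2\sum_{T=2,4,8,\dots}n_3(14T)\,T^{-5}+C_2=:C_3,
\]
which is an absolute constant. We integrate in $x$ and let $N\to\infty$, using Fatou's lemma. For every $\mu\in\Pc$, this yields
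\begin{equation}\label{Conc}
\liminf_{n\in E}\mu\bigl(\{x\,;\,\|nx\|\le\eta\}\bigr)\le C_3/M\le14C_3/r .
\end{equation}

For the last assertion, fix $r_0$, and let $\eta$ be given by \eqref{Conc} for $E_{r_0}$. Let $r\ge r_0$, let $\mu\in\Pc$, and put $\nu=\mu*\tilde\mu$. For $n\in E_{r_0}$ and $1\le t\le r$ we have $tn\in E_r$. Summing a geometric series gives
\[
\frac1r\sum_{t=1}^r|\wh\mu(tn)|^2\le\nu\bigl(\{x\,;\,\|nx\|\le\eta\}\bigr)+\frac1{2\eta r}.
\]
Hence $\delta(E_r)^2\le14C_3/r_0+1/(2\eta r)$. We let $r\to\infty$, and then $r_0\to\infty$. \qed

\subsection{Proof of Theorem \ref{ThC}}
The Dirac mass at $0$ is invariant, so we may assume that $\mu(\{0\})=0$. Choose $\theta$ with $C_2\theta^5\le\varepsilon/2$, and let $\eta$ be given by Proposition \ref{Density} for $\varepsilon/2$. Let $X_N$ be the set of $x\in\T$ for which \eqref{NoDeep} fails. Averaging over $G_N$ and using invariance, we get
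\[
\mu\bigl(\{x\,;\,\|x\|\le\eta\}\bigr)\le\varepsilon+\mu(X_N).
\]
Let $x\in X_N$, and let $u$ violate \eqref{NoDeep}. Then $\|uu'x\|\le e^{-\theta N/2}$ for all $u'\in G_{\theta N/14}$. For $N$ large, the products $uu'$ make up a proportion at least $c_0>0$ of $G_{8N}$, with $c_0$ independent of $x$ and $N$. By invariance again,
\[
c_0\,\mu(X_N)\le\mu\bigl(\{x\,;\,\|x\|\le e^{-\theta N/2}\}\bigr),
\]
which tends to $\mu(\{0\})=0$. This proves the first assertion.

If $\mu\in\mathcal I\cap\Pc$, then $\nu=\mu*\tilde\mu\in\mathcal I\cap\Pc$. Every arc $A$ of length at most $\eta$ therefore satisfies $\mu(A)^2\le\nu(\{x\,;\,\|x\|\le\eta\})\le\varepsilon$. For open arcs this bound passes to $w^*$-limits, so $\mathcal I\cap\Pc$ is closed in the compact set $\mathcal I$. Taking $\varepsilon=1/2$, we also get
\[
|\wh\mu(1)|^2=\wh\nu(1)\le1-\tfrac12(1-\cos2\pi\eta).
\]
For $n\ne0$, the same bound applies to the image of $\mu$ under $x\mapsto nx$, which also belongs to $\mathcal I\cap\Pc$. \qed

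\subsection{The case of few generators}
The constants $c$ and $\eta$ in our theorems are ineffective, because Theorem \ref{ThD} counts the exceptional scales without locating them.

The number seven comes from \eqref{Series}. In rank $r$, a scale which is not $K$-exceptional contributes a density of order $K^{1-r}\log K$, and this has to beat the factor $K^5$ of Theorem \ref{ThD}. The eighth generator allows us to avoid the prime $\ell$ in Claim \ref{Detect}. For the Furstenberg set our argument gives no upper bound, and we are left with the following questions.

\begin{question}
Is every semigroup generated by $r$ distinct primes, $2\le r\le7$, a Kazhdan set?
\end{question}

\begin{question}
Is $\delta(E)=1/r$ when $E$ is generated by $r$ distinct primes? In particular, is $\delta(F)=1/2$?
\end{question}

\end{document}
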